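\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ud}{\,\mathrm{d}}
\DeclareMathOperator{\diam}{diam}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem*{thmA}{Theorem A}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\allowdisplaybreaks

\title{\bf The sharp mass threshold for quasiconformal Jacobians on Heisenberg groups and contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\noindent\small{\bf Abstract}: We determine exactly which logarithmic potentials on the Heisenberg group $\HH^n$ give Jacobians of quasiconformal maps, up to a bounded factor. This settles, in its correct form, a conjecture of Austin, who treated measures of small total variation on $\HH^1$. It follows that a normal contact form with integrable $Q'$ curvature is bi-Lipschitz equivalent to $\HH^1$ if and only if its total $Q'$ curvature is less than half that of the CR sphere. For quasilogarithmic potentials, on $\HH^n$ and on every closed contact manifold, we show that doubling is the only obstruction. The maps come from a contact flow which is controlled by estimating a singular integral along curves.}

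\medskip
{{\bf 2020 MSC:} 30L10, 53C17, 30C65, 32V20}

\section{Introduction}

The curvature integral of a surface controls its metric geometry. By a theorem of Bonk and Lang \cite{BL}, a complete surface homeomorphic to $\R^2$ is bi-Lipschitz equivalent to $\R^2$ as soon as
\begin{align*}
\int K_g^+\ud V_g<2\pi\qquad\text{and}\qquad\int K_g^-\ud V_g<\infty,
\end{align*}
with a constant depending only on these two integrals. A capped cylinder shows that $2\pi$ is optimal.

In higher dimensions the role of $K_g$ passes to the $Q$ curvature, and the question becomes a case of the problem of David and Semmes \cite{DS}: which weights are comparable to Jacobians of quasiconformal maps? Bonk, Heinonen and Saksman \cite{BHS} solved it for exponentials of logarithmic potentials of small mass. Wang \cite{Wang1} reached the sharp threshold for smooth normal metrics on Euclidean space, and Chang, Prywes and Yang \cite{CPY} treated small perturbations of the round $4$-sphere.

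In CR geometry the model space is the Heisenberg group $\HH^n$, with its sub-Riemannian metric $g$, Carnot--Carath\'eodory distance $d$, origin $o$ and Hausdorff dimension $N=2n+2$. Here quasiconformal maps are harder to construct, because they must preserve the contact distribution. For a finite signed Borel measure $\mu$ of total variation $\|\mu\|$, a homeomorphism $f$ and a Borel function $u$, we write
\begin{gather*}
\Lambda_\mu(x)=\int\log\frac{\max\{1,d(o,y)\}}{d(x,y)}\ud\mu(y),\\
J_f(x)=\limsup_{r\to0}\frac{|f(B(x,r))|}{|B(x,r)|},\qquad
d_u(x,y)=\inf_\gamma\int_\gamma e^{u}\ud s,
\end{gather*}
where $\gamma$ runs over rectifiable curves from $x$ to $y$. We put $\Lambda_\mu=0$ where the integral is not absolutely convergent. For quasiconformal $G$, the function $\Lambda_\mu\circ G$ is called a \emph{quasilogarithmic potential}. The best result known to us is the following.

\begin{thmA}[Austin \cite{Austin}]
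For every $K\geq1$ there is $\epsilon>0$ with the following property. If $G$ is a $K$-quasiconformal map of $\HH^1$, $\|\mu\|\leq\epsilon$ and $\int\log^+d(o,y)\ud|\mu|<\infty$, then $e^{4\Lambda_\mu\circ G}$ is comparable to the Jacobian of a quasiconformal map of $\HH^1$.
\end{thmA}

Austin \cite[Section 1.3]{Austin} set the goal of a sub-Riemannian version of the theorem of Bonk, Heinonen, Saksman and Wang. He conjectured that smallness can be replaced by
\begin{align}\label{conj}
\|\mu\|<\infty\qquad\text{and}\qquad\mu(\HH^1)<1.
\end{align}
(His measures are twice ours, so his threshold is $2$.) In this direction Wang and Yang \cite{WY1,WY2} proved $A_1$ and strong $A_\infty$ estimates for such weights, and deduced isoperimetric and Sobolev--Poincar\'e inequalities. These estimates do not produce a map.

Taken literally, the conjecture needs two corrections.
\begin{enumerate}
\item[(1)] Heavy atoms must be excluded. The measure $\mu=2\delta_p-2\delta_q$ satisfies \eqref{conj}, but $e^{N\Lambda_\mu}$ is not integrable near $p$.
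\item[(2)] The threshold must depend on $G$. For $\beta>1$ there is a quasiconformal $G$ with $d(o,G(x))\simeq d(o,x)^\beta$; see Remark \ref{rem beta}. If $\mu=\beta^{-1}\delta_o$, then $e^{N\Lambda_\mu\circ G}$ is not integrable near $o$.
\end{enumerate}
Our first theorem says that for logarithmic potentials nothing else goes wrong, in any dimension.

\begin{thm}\label{main thm}
Let $\mu$ be a finite signed measure on $\HH^n$, $n\geq1$, and let $u=\Lambda_\mu$. There are a quasiconformal map $f$ of $\HH^n$ and a constant $C$ with
\begin{align}\label{jac}
C^{-1}e^{Nu}\leq J_f\leq Ce^{Nu}\qquad\text{a.e.}
\end{align}
if and only if
\begin{align}\label{mass}
\mu(\HH^n)<1\qquad\text{and}\qquad\mu(\{x\})<1\quad\text{for every }x.
\end{align}
In this case $f$ can be chosen so that also
\begin{align}\label{bilip}
C^{-1}d_u(x,y)\leq d(f(x),f(y))\leq Cd_u(x,y)\qquad\text{for all }x,y.
\end{align}
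If $\|\mu\|\leq M$ and $\mu^+(\HH^n)\leq1-\kappa$ with $\kappa>0$, then $C$ and the dilatation of $f$ depend only on $n$, $M$ and $\kappa$.
\end{thm}

The CR counterpart of the $Q$ curvature is the $Q'$ curvature of Case and Yang \cite{CY}; see also \cite{BFM}. Let $c'$ be half of the total $Q'$ curvature of the CR sphere $\mathbb S^3$. Let $\theta$ be the standard contact form and $\|\cdot\|$ the Kor\'anyi gauge on $\HH^1$. Following \cite{WY1,WY2}, we call a smooth pseudo-Einstein contact form $\hat\theta=e^{2u}\theta$ with $Q'_{\hat\theta}\in L^1(\mathrm dV_{\hat\theta})$ \emph{normal} if
\begin{align}\label{normal}
u(x)=\frac1{c'}\int_{\HH^1}\log\frac{\|y\|}{\|y^{-1}x\|}\,Q'_{\hat\theta}(y)\ud V_{\hat\theta}(y)+\mathrm{const}.
\end{align}

\begin{cor}\label{cor Q}
Let $\hat\theta=e^{2u}\theta$ be normal. Then $(\HH^1,d_u)$ is bi-Lipschitz equivalent to $(\HH^1,d)$ if and only if
\begin{align*}
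\int_{\HH^1}Q'_{\hat\theta}\ud V_{\hat\theta}<c'.
\end{align*}
If $\int (Q'_{\hat\theta})^+\ud V_{\hat\theta}<c'$, the bi-Lipschitz constant depends only on the two integrals $\int (Q'_{\hat\theta})^{\pm}\ud V_{\hat\theta}$.
\end{cor}

Our second theorem gives the exact answer for quasilogarithmic potentials, and it needs neither a group structure nor conformal flatness. From now on $X$ denotes either $\HH^n$ or a closed connected contact manifold of dimension $2n+1$. In the closed case $g$ is any smooth metric on the contact distribution, scaled so that $\diam X=1$, the point $o$ is arbitrary, and $|\cdot|$ is a smooth volume.

A homeomorphism $f$ of $X$ is \emph{$\eta$-quasisymmetric}, for a homeomorphism $\eta$ of $[0,\infty)$, if $d(x,y)\leq t\,d(x,z)$ implies $d(f(x),f(y))\leq\eta(t)\,d(f(x),f(z))$. On $\HH^n$ these are exactly the quasiconformal maps. A locally integrable weight $w$ is \emph{doubling} if $\int_{B(x,2r)}w\leq D\int_{B(x,r)}w$ for some $D$ and all $x,r$.

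\begin{thm}\label{general thm}
Let $\mu$ be a finite signed measure on $X$, let $G$ be an $\eta$-quasisymmetric map of $X$, and let $u=\Lambda_\mu\circ G$. The following are equivalent.
\begin{enumerate}
\item[(1)] There is a quasisymmetric map $f$ of $X$ satisfying \eqref{jac}.
\item[(2)] The weight $e^{Nu}$ is doubling.
\item[(3)] There are $\kappa\in(0,1]$ and $A\geq0$ such that, for all $x$ and $0<r\leq R\leq\diam X$,
\begin{align*}
\fint_{B(x,r)}u-\fint_{B(x,R)}u\leq(1-\kappa)\log\frac Rr+A.
\end{align*}
\end{enumerate}
When they hold, $f$ can be chosen to satisfy \eqref{bilip} too. The constants in each assertion depend only on those in the assumed one and on $X$, $\eta$ and a bound for $\|\mu\|$.
\end{thm}

\begin{cor}\label{cor closed}
Let $X$ be closed and $u=\Lambda_\mu$. A quasisymmetric map satisfying \eqref{jac} and \eqref{bilip} exists if and only if $\mu(\{x\})<1$ for every $x$. If $\|\mu\|\leq M$, $\kappa\in(0,1]$, and $\mu(B)\leq1-\kappa$ for all balls of radius at most $r_0$, then the constants depend only on $X,M,\kappa,r_0$.
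\end{cor}

\begin{rem}
To our knowledge, even the case of small $\|\mu\|$ is new for $n\geq2$ and for closed contact manifolds. The contact hypothesis matters. On the quaternionic Heisenberg groups every global quasiconformal map is a similarity, by Pansu \cite{Pansu}, and so has constant Jacobian.
\end{rem}

The proof starts from an idea of Zhang \cite[Lemma 2.6]{Zhang}. To prove the Chern--Gauss--Bonnet inequality, he bounded the length of a ray by separating from the potential a singular integral of mass less than $1/2$, and applying the Jensen inequality and Fubini's theorem to it. (For volume integrals this use of Jensen's inequality appears in Brezis and Merle \cite{BM}.) We apply his argument at every scale along a geodesic. This leads to two estimates.
\begin{enumerate}
\item[(1)] The distances of the intermediate metrics $e^{2su}g$, $0\leq s\leq1$, are known in advance:
$d_{su}(x,y)\simeq r\exp\big(s\fint_{B(x,r)}u\big)$ with $r=d(x,y)$ (Lemma \ref{length}).
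\item[(2)] For a contact flow $f_s$ designed from these distances, the logarithmic error $E(s)$ between $f_s^*g$ and $e^{2su}g$ satisfies the linear inequality $E'\leq C(1+E)$ (Theorem \ref{discrete thm}).
\end{enumerate}
Estimate (1) is a relative of the strong $A_\infty$ theorems in \cite{Wang2,WY2}. Quasiconformal contact flows are due to Kor\'anyi and Reimann \cite{KR}, and the use of flows to prescribe Jacobians is due to \cite{BHS,Austin}. In those two papers each vector field is built from the map obtained so far. Its distortion then grows with the dilatation of that map, which forces the mass to be small. Estimate (1) lets us choose the radial profiles of all the fields before the flow starts, and this removes the smallness assumption.

Section \ref{sec 2} contains the length estimate and the construction of the map, first for finitely many poles and then in general. In Section \ref{sec 3} we prove the converse and deduce the results above. Two elementary lemmas are proved in the Appendix.

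\section{Construction of the parametrization}\label{sec 2}

\subsection{Preliminaries}

We write $\HH^n=\R^{2n}\times\R$, with product and gauge
\begin{align*}
(z,t)(z',t')=\Big(z+z',\,t+t'+2\sum_{k=1}^n(z'_kz_{n+k}-z_kz'_{n+k})\Big),\qquad\|(z,t)\|=(|z|^4+t^2)^{1/4}.
\end{align*}
The contact form is $\theta=\mathrm dt+2\sum_{k=1}^n(z_k\,\mathrm dz_{n+k}-z_{n+k}\,\mathrm dz_k)$. The left invariant fields
\begin{align*}
W_k=\partial_{z_k}+2z_{n+k}\partial_t,\qquad W_{n+k}=\partial_{z_{n+k}}-2z_k\partial_t\qquad(1\leq k\leq n)
\end{align*}
form a $g$-orthonormal frame of $\ker\theta$, and $d(x,y)\simeq\|y^{-1}x\|$. Here $\simeq$ means that the ratio lies between two positive constants. Vectors in the contact distribution are called horizontal.

By Darboux's theorem a closed $X$ is covered by contact charts in $\HH^n$, and $d(x,y)\simeq\|y^{-1}x\|$ on compact subsets of each chart. In both cases $(X,d)$ is a proper geodesic space, and $|B(x,r)|\simeq r^N$ for $0<r\leq\diam X$. Balls are open. We quote two further facts, neither of which is used in this section.
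\begin{enumerate}
\item[(F1)] A homeomorphism of $\HH^n$ is quasiconformal if and only if it is quasisymmetric, quantitatively \cite{HK1,KR}.
\item[(F2)] A quasisymmetric map $f$ of $X$ satisfies $|f(E)|=\int_EJ_f$ for all Borel sets $E$ \cite{HK2,MM}.
\end{enumerate}

It is convenient to allow a different radial profile at each pole. A \emph{potential of mass at most $M$} is a function
\begin{align}\label{v def}
v(x)=\int_X\varphi(y,\log d(x,y))\ud\nu(y),
\end{align}
where $\nu\geq0$, $\nu(X)\leq M$, and $\varphi(y,\tau)$ is Borel in $y$ and $1$-Lipschitz in $\tau\in\R$. We require that $\varphi(y,\log^+d(o,y))$ be $\nu$-integrable. If $X$ is closed, we also require $\varphi(y,\tau)=0$ for $\tau\geq0$. The regular part of $v$ and the singular integral at scale $r$ are
\begin{align*}
v_r(x)=\int_X\varphi\big(y,\log\max\{r,d(x,y)\}\big)\ud\nu(y),\qquad
b_r(x)=\int_{B(x,r)}\log\frac r{d(x,y)}\ud\nu(y).
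\end{align*}
The set $Z=\{b_r=\infty\}$ does not depend on $r$. The next two lemmas are proved in Section \ref{appendix}.

\begin{lem}\label{basic}
For a potential of mass at most $M$,
\begin{gather}
|v_r(x)-v_R(x)|\leq M\Big|\log\frac Rr\Big|,\qquad|v_r(x)-v_r(x')|\leq M\log\Big(1+\frac{d(x,x')}r\Big),\label{b1}\\
|v(x)-v_r(x)|\leq b_r(x)\qquad\text{for }x\notin Z.\label{b2}
\end{gather}
Moreover $|Z|=0$, and
\begin{align}\label{b3}
\fint_{B(x,r)}|v-v_r(x)|\leq C(X)M\qquad\text{for }0<r\leq\diam X.
\end{align}
\end{lem}

\begin{lem}\label{reduction}
Let $u=\Lambda_\mu\circ G$ be as in Theorem \ref{general thm}. There are a potential $v$ of mass at most $C(\eta)\|\mu\|$ and a constant $c$, equal to $0$ if $X$ is closed, such that
\begin{align*}
|u-v-c|\leq C(\eta)\|\mu\|\qquad\text{outside }Z.
\end{align*}
If $\eta(t)\leq C_1t^\beta$ for $t\geq1$, then $v_r-v_R\leq\beta\mu^+(X)\log(R/r)+C(\eta,C_1)\|\mu\|$ for $r\leq R$.
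\end{lem}

For the rest of this section, $v$ is a potential of mass at most $M$ such that, for some $\kappa\in(0,1]$ and $A\geq0$,
\begin{align}\label{slope}
v_r(x)-v_R(x)\leq(1-\kappa)\log\frac Rr+A\qquad\text{for all }x\in X,\ 0<r\leq R.
\end{align}
Unless stated otherwise, $C$ and the constants in $\simeq$ depend only on $X,M,\kappa,A$. For closed $X$ we have $v_R=0$ when $R\geq1$, so it is enough to check \eqref{slope} for $R\leq\diam X$.

\subsection{Singular integral and length of curves}

The first lemma isolates the Jensen--Fubini step of \cite{Zhang}.

\begin{lem}\label{jensen}
Suppose $\nu(B(z,2r))\leq1/2$. For every $p>0$ and every finite measure $\omega\geq0$ carried by $B(z,r)$,
\begin{align*}
\int e^{pb_r}\ud\omega\leq\sup_{y\in X}\int\max\Big\{1,\frac r{d(x,y)}\Big\}^{p/2}\ud\omega(x).
\end{align*}
\end{lem}

\begin{proof}
For $x\in B(z,r)$, only the ball $B=B(z,2r)$ contributes to $b_r(x)$. We may assume $\nu(B)>0$. Since $\nu(B)\leq1/2$, Jensen's inequality gives
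\begin{align*}
e^{pb_r(x)}\leq\exp\Big(\fint_B\frac p2\log^+\frac r{d(x,y)}\ud\nu(y)\Big)\leq\fint_B\max\Big\{1,\frac r{d(x,y)}\Big\}^{p/2}\ud\nu(y).
\end{align*}
Integrate in $x$ and exchange the integrals.
\end{proof}

\begin{lem}\label{length}
For $0\leq s\leq1$, $x\neq x'$ and $r=d(x,x')$,
\begin{align}\label{length est}
d_{sv}(x,x')\simeq r\,e^{sv_r(x)},
\end{align}
whatever values $v$ is given on $Z$.
\end{lem}

\begin{proof}
The function $sv$ is a potential of mass at most $M$ which satisfies \eqref{slope}. So we may take $s=1$.

\emph{Step 1: the upper bound.} Let $\gamma:[0,r]\to X$ be a unit speed minimizing geodesic from $x$ to $x'$. For a dyadic subinterval $I$ of $[0,r]$, let $z_I$ be the image of its midpoint. Call $I$ \emph{heavy} if $\nu(B(z_I,2|I|))>1/2$, and \emph{light} otherwise.

Since $\gamma$ is an isometric embedding, each point of $X$ lies in at most four of the balls $B(z_I,2|I|)$ of a given generation. Each generation therefore has at most $8M$ heavy intervals. It follows that the maximal light intervals cover almost all of $[0,r]$, and that each generation has at most $16M+1$ of them.

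Let $I$ be light, with $|I|=2^{-k}r$. Given $y\in X$, let $\gamma(t_*)$ be a point of $\gamma(\bar I)$ nearest to $y$. Then $|t-t_*|\leq2d(\gamma(t),y)$ for $t\in I$, and Lemma \ref{jensen} gives
\begin{align}\label{light}
\int_Ie^{b_{|I|}(\gamma(t))}\ud t\leq\sup_{t_*\in\bar I}\int_I\Big(\frac{2|I|}{|t-t_*|}\Big)^{1/2}\ud t\leq4|I|.
\end{align}
In particular $\gamma(t)\notin Z$ for almost every $t\in I$. By \eqref{slope} and \eqref{b1},
\begin{align*}
v_{|I|}(\gamma(t))\leq v_r(x)+(1-\kappa)k\log2+A+M\log2.
\end{align*}
Together with \eqref{b2} and \eqref{light}, this yields $\int_Ie^{v(\gamma(t))}\ud t\leq C2^{-\kappa k}re^{v_r(x)}$. Summing over the maximal light intervals proves the upper bound.

\emph{Step 2: the lower bound.} Let $\gamma$ be any rectifiable curve from $x$ to $x'$, parametrized by arc length. For $0\leq\rho\leq r$, let $t(\rho)$ be the first time at which $d(x,\gamma(t))=\rho$, and put $z_\rho=\gamma(t(\rho))$. We have $t(\rho')-t(\rho)\geq\rho'-\rho$ for $\rho\leq\rho'$. So the image of Lebesgue measure under $t(\cdot)$ is at most Lebesgue measure, and
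\begin{align*}
\int_\gamma e^v\ud s\geq\int_0^re^{v(z_\rho)}\ud\rho.
\end{align*}
Since $d(z_\rho,y)\geq|\rho-d(x,y)|$,
\begin{align*}
\frac1r\int_0^rb_r(z_\rho)\ud\rho\leq\int_X\frac1r\int_0^r\log^+\frac r{|\rho-d(x,y)|}\ud\rho\ud\nu(y)\leq2M.
\end{align*}
Thus $z_\rho\notin Z$ for almost every $\rho$, and for these $\rho$ we have $v(z_\rho)\geq v_r(x)-M\log2-b_r(z_\rho)$. Jensen's inequality now gives $\int_\gamma e^v\ud s\geq e^{-3M}re^{v_r(x)}$.
\end{proof}

\subsection{The contact flow}

A vector field $V$ is \emph{contact} if its flow preserves the contact distribution. The Lie derivative $\mathcal L_Vg$ is then defined on horizontal vectors. We need contact fields which expand at a prescribed rate depending on the distance to a point, with bounded distortion. They are variants of the field with Hamiltonian $t\log\|x\|$ used by Miner \cite{Miner} and Austin \cite{Austin}.

\begin{lem}\label{field}
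There is $\tau_0=\tau_0(X)\leq0$ with the following property. Let $h\in C^\infty(\R)$ be constant near $-\infty$ and near $+\infty$, with $|h'|+|h''|\leq L$. If $X$ is closed, assume that $h=0$ on $[\tau_0,\infty)$. Then there are contact vector fields $V[h,q]$, $q\in X$, smooth jointly in $q$ and $x$, such that
\begin{align}\label{strain}
\Big|\frac12(\mathcal L_{V[h,q]}g)(w,w)-h(\log d(x,q))\Big|\leq C(X)L
\end{align}
for every unit horizontal vector $w$ at every point $x$.
\end{lem}

\begin{proof}
For $H\in C^\infty(\HH^n)$ put
\begin{align*}
V_H=H\partial_t+\sum_{k=1}^{2n}a_kW_k,\qquad a_k=-\frac14W_{n+k}H,\quad a_{n+k}=\frac14W_kH\quad(1\leq k\leq n).
\end{align*}
Cartan's formula gives $\mathcal L_{V_H}\theta=(\partial_tH)\theta$, so $V_H$ is contact. The bracket $[V_H,W_l]$ is therefore horizontal. As all $[W_k,W_l]$ are multiples of $\partial_t$, it equals $-\sum_k(W_la_k)W_k$. Hence, for any smooth horizontal metric $g_{kl}=g(W_k,W_l)$ and $w=\sum w_kW_k$,
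\begin{align}\label{lie}
\frac12(\mathcal L_{V_H}g)(w,w)=g(Sw,w)+\frac12\sum_{k,l}V_H(g_{kl})w_kw_l,\qquad S=(W_la_k)_{k,l}.
\end{align}
For $H=2t$ we have $a_k=z_k$ for all $k$, so $S=\mathrm{Id}$.

Now take $H=2t\psi$ with $\psi(x)=h(\log\|x\|)$. This is smooth, because $\psi$ is constant near the origin. By homogeneity,
\begin{align*}
|t|\leq\|x\|^2,\qquad|W_kt|\leq2\|x\|,\qquad|W_k\psi|\leq\frac{C(n)L}{\|x\|},\qquad|W_lW_k\psi|\leq\frac{C(n)L}{\|x\|^2}.
\end{align*}
The Leibniz rule gives
\begin{align}\label{size}
|S-\psi\,\mathrm{Id}|\leq C(n)L,\qquad|a_k|\leq C(n)(|\psi|+L)\|x\|,\qquad|H|\leq2|\psi|\,\|x\|^2.
\end{align}
On $\HH^n$, let $\tau_0=0$ and let $V[h,q]$ be the left translate of $V_H$ by $q$. The $g_{kl}$ are constant and $\log d(x,q)-\log\|q^{-1}x\|$ is bounded, so \eqref{strain} follows from \eqref{lie} and \eqref{size}.

Let $X$ be closed. Take a finite smooth partition of unity $\{\chi_\alpha\}$ subordinate to contact charts. Choose $\tau_0\leq0$ so that, for $q\in\operatorname{supp}\chi_\alpha$, the closed $d$-ball and the closed gauge ball of radius $e^{\tau_0}$ about $q$ lie in a fixed compact subset of the chart. The field just constructed in that chart is supported in the gauge ball. So it extends by zero to a contact field $V_\alpha[h,q]$ on $X$.

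Since $|h(\tau)|\leq L|\tau-\tau_0|$, the coefficients of $V_\alpha[h,q]$ are bounded by $C(X)L$, by \eqref{size}. The last term in \eqref{lie} obeys the same bound. Hence $V_\alpha[h,q]$ satisfies \eqref{strain} on the union of the two balls, and both terms in \eqref{strain} vanish outside it. We put $V[h,q]=\sum_\alpha\chi_\alpha(q)V_\alpha[h,q]$. The weights do not depend on $x$, so this field is contact and satisfies \eqref{strain}.
\end{proof}

\subsubsection{Discrete case}

\begin{thm}\label{discrete thm}
Suppose that the potential is a finite sum
\begin{align*}
v(x)=\sum_{i=1}^km_i\,\varphi_i(\log d(x,y_i)),\qquad m_i>0,\quad\sum_im_i\leq M,
\end{align*}
where each $\varphi_i$ is constant near $-\infty$ and near $+\infty$, and that \eqref{slope} holds. Then there is a smooth contact diffeomorphism $f$ of $X$ such that $|Df(w)|\simeq e^{v(x)}|w|$ for all horizontal vectors $w$ at all points $x$.
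\end{thm}

\begin{proof}
\emph{Step 1: the profiles.} Let $P_i(\tau)=\tau+v_{e^\tau}(y_i)$ and
\begin{align*}
\tilde P_i(\tau)=\kappa\tau+\sup_{\sigma\leq\tau}\big(P_i(\sigma)-\kappa\sigma\big),\qquad\rho_{i,s}(\tau)=(1-s)\tau+s\tilde P_i(\tau)\qquad(0\leq s\leq1).
\end{align*}
By \eqref{slope}, $P_i\leq\tilde P_i\leq P_i+A$. The function $\rho_{i,s}(\tau)-\kappa\tau$ is continuous and nondecreasing. Hence $\rho_{i,s}$ is a homeomorphism of $\R$ with $\kappa^{-1}$-Lipschitz inverse. Lemma \ref{length} says that
\begin{align}\label{predict}
\big|\log d_{sv}(x,y_i)-\rho_{i,s}(\log d(x,y_i))\big|\leq C\qquad\text{for }x\neq y_i.
\end{align}
Fix a smooth probability density $\zeta$ supported in $[0,1]$, and define
\begin{align*}
h_{i,s}(\tau)=\int\varphi_i\big(\rho_{i,s}^{-1}(\tau+A-\tau_0+\sigma)\big)\zeta(\sigma)\ud\sigma.
\end{align*}
Since $\varphi_i\circ\rho_{i,s}^{-1}$ is $\kappa^{-1}$-Lipschitz,
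\begin{align}\label{h est}
|h_{i,s}'|+|h_{i,s}''|\leq C,\qquad|h_{i,s}\circ\rho_{i,s}-\varphi_i|\leq C.
\end{align}
The functions $h_{i,s}$ and their $\tau$-derivatives are jointly continuous in $(s,\tau)$. Outside a compact interval independent of $s$, we have $h_{i,s}=\varphi_i(\pm\infty)$. If $X$ is closed, then $P_i(0)=0$, so $\rho_{i,s}(0)\leq A$ and $h_{i,s}=0$ on $[\tau_0,\infty)$. Thus Lemma \ref{field} applies to every $h_{i,s}$.

\emph{Step 2: the flow.} We let the poles move with the field that they generate. Solve the system
\begin{align*}
\dot q_l(s)=\sum_im_iV[h_{i,s},q_i(s)](q_l(s)),\qquad q_l(0)=y_l\qquad(1\leq l\leq k),
\end{align*}
and let $f_s$ be the flow of $V_s=\sum_im_iV[h_{i,s},q_i(s)]$, with $f_0=\mathrm{id}$.

Both exist on $[0,1]$. This is clear for closed $X$. On $\HH^n$ the $h_{i,s}$ are bounded, so \eqref{size} gives
\begin{align*}
\big|V_s(\|x\|^4)\big|\leq C'\Big(\|x\|^4+\sum_i\|q_i(s)\|^4\Big),
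\end{align*}
with $C'$ depending on $v$. This excludes blow-up, first for the poles, and then for every trajectory in either time direction. Thus each $f_s$ is a smooth contact diffeomorphism of $X$. By uniqueness, $f_s(y_i)=q_i(s)$.

\emph{Step 3: the error.} For a unit horizontal vector $w$ at $x$, put
\begin{align*}
e(s,w)=\log|Df_s(w)|-sv(x),\qquad E(s)=\sup_w|e(s,w)|,
\end{align*}
where the supremum is over all base points as well. We have $\partial_sf_s^*g=f_s^*\mathcal L_{V_s}g$. By \eqref{strain} and \eqref{h est},
\begin{align}\label{error}
|\partial_se(s,w)|\leq C+\sum_im_i\Big|h_{i,s}\big(\log d(f_s(x),f_s(y_i))\big)-\varphi_i\big(\log d(x,y_i)\big)\Big|.
\end{align}
The right side is bounded by a constant depending on $v$. So $E$ is finite and continuous, and $E(0)=0$.

The map $f_s$ is a bijection of the set of horizontal curves. By the definition of $E$, the length of $f_s\circ\gamma$ is within a factor $e^{E(s)}$ of $\int_\gamma e^{sv}$. Therefore
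\begin{align*}
e^{-E(s)}d_{sv}(x,y)\leq d(f_s(x),f_s(y))\leq e^{E(s)}d_{sv}(x,y).
\end{align*}
With \eqref{predict}, this gives for $x\neq y_i$
\begin{align*}
\big|\log d(f_s(x),f_s(y_i))-\rho_{i,s}(\log d(x,y_i))\big|\leq C+E(s).
\end{align*}
By \eqref{h est}, the $i$-th absolute value in \eqref{error} is at most $C(1+E(s))$. It is zero if $x=y_i$. As $\sum m_i\leq M$, we obtain
\begin{align*}
E(s)\leq C\int_0^s(1+E(\sigma))\ud\sigma.
\end{align*}
Gronwall's inequality gives $E(1)\leq C$, and $f=f_1$ is the required map.
\end{proof}

\subsubsection{General case}

\begin{thm}\label{potential thm}
Let $v$ be a potential of mass at most $M$ satisfying \eqref{slope}. There is a quasisymmetric map $f$ of $X$, with distortion function depending only on $X,M,\kappa,A$, such that $J_f\simeq e^{Nv}$ a.e. and
\begin{align}\label{two sided}
d(f(x),f(y))\simeq\ell(x,d(x,y)),\qquad\text{where }\ell(x,r)=re^{v_r(x)}.
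\end{align}
\end{thm}

\begin{proof}
\emph{Step 1: discretization.} For a large integer $j$, let $K_j=\bar B(o,j)$, and let $\langle r\rangle$ be the point of $[1/j,j^2]$ nearest to $r$. Partition $K_j$ into finitely many Borel sets $E_i$ of diameter at most $1/j$, and discard those with $\nu(E_i)=0$. Choose $y_i\in E_i$ and put
\begin{align*}
m_i=\nu(E_i),\qquad\varphi_i(\tau)=\fint_{E_i}\varphi(y,\log\langle e^\tau\rangle)\ud\nu(y),\qquad v^j=\sum_im_i\varphi_i(\log d(\cdot,y_i)).
\end{align*}
For $y\in E_i$, replacing $y_i$ by $y$ changes $\langle\max\{r,d(x,y_i)\}\rangle$ by a factor of at most $2$. So
\begin{align}\label{approx}
|v^j_r-\tilde v^j_r|\leq M\log2,\qquad\text{where }\ \tilde v^j_r(x)=\int_{K_j}\varphi\big(y,\log\langle\max\{r,d(x,y)\}\rangle\big)\ud\nu(y).
\end{align}
For fixed $x,r$ the truncation in this integral has no effect when $j$ is large. Hence $\tilde v^j_r(x)\to v_r(x)$.

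We check \eqref{slope} for $v^j$. If $d(x,y)\leq j^2$, then $\langle\max\{r,d(x,y)\}\rangle=\max\{\langle r\rangle,d(x,y)\}$. If $d(x,y)>j^2$, neither expression depends on $r$. Therefore, for $r\leq R$,
\begin{align*}
\tilde v^j_r-\tilde v^j_R\leq v_{\langle r\rangle}-v_{\langle R\rangle}+\nu(X\setminus K_j)\log\frac Rr.
\end{align*}
For large $j$ it follows that $v^j$ satisfies \eqref{slope} with constants $\kappa/2$ and $A+2M$. Theorem \ref{discrete thm} and Lemma \ref{length} give diffeomorphisms $f^j$ such that, uniformly in $j$,
\begin{align}\label{fj}
d(f^j(x),f^j(y))\simeq d_{v^j}(x,y)\simeq re^{v^j_r(x)},\qquad r=d(x,y).
\end{align}
On $\HH^n$ we compose with a left translation to get $f^j(o)=o$.

\emph{Step 2: the limit.} For $r\leq1$, the right side of \eqref{fj} is at most $Cr^{\kappa/2}e^{v^j_1(x)}$. The functions $v^j_1$ are locally uniformly bounded, by \eqref{approx} and \eqref{b1}. By the Arzel\`a--Ascoli theorem, a subsequence of $f^j$ converges locally uniformly to a map $f$. It satisfies \eqref{two sided}, by \eqref{approx} and \eqref{fj}.

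From \eqref{slope} and \eqref{b1} we get
\begin{align}\label{ell}
\ell(x,tr)\leq e^At^\kappa\ell(x,r)\quad(t\leq1),\qquad\ell(x,tr)\leq t^{1+M}\ell(x,r)\quad(t\geq1).
\end{align}
So $f$ is continuous, injective and proper. By invariance of domain it is a homeomorphism onto $X$. By \eqref{ell} it is quasisymmetric, with distortion function $C\max\{t^\kappa,t^{1+M}\}$, and
\begin{align*}
B\big(f(x),C^{-1}\ell(x,r)\big)\subset f(B(x,r))\subset B\big(f(x),C\ell(x,r)\big).
\end{align*}
Thus $|f(B(x,r))|/|B(x,r)|\simeq e^{Nv_r(x)}$ for small $r$. For $x\notin Z$ we have $b_r(x)\to0$ as $r\to0$, so $v_r(x)\to v(x)$. Hence $J_f\simeq e^{Nv}$ outside $Z$.
\end{proof}

\section{The sharp threshold}\label{sec 3}

\subsection{Doubling weights}

We no longer assume \eqref{slope}. Lemma \ref{jensen}, whose proof did not use it, shows that it follows from doubling.

\begin{lem}\label{doubling}
Let $v$ be a potential of mass at most $M$. If $e^{Nv}$ is doubling with constant $D$, then \eqref{slope} holds with $\kappa,A$ depending only on $X,M,D$.
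\end{lem}

\begin{proof}
In this proof constants depend on $X,M,D$. Write $w(B)=\int_Be^{Nv}$, and let $0<r\leq\diam X$. We claim that
\begin{align}\label{volume}
w(B(x,r))\simeq\big(re^{v_r(x)}\big)^N.
\end{align}
The lower bound follows from \eqref{b3} and Jensen's inequality.

For the upper bound, take a minimizing geodesic of length $r/2$ starting at $x$. Let $k=\lceil2M\rceil+1$ and $r'=r/(8k)$. There are $k$ disjoint balls of radius $2r'$ centered on the geodesic. One of them, $B(z,2r')$, has $\nu$-measure at most $1/2$. By \eqref{b1} and \eqref{b2}, we have $v\leq v_r(x)+C+b_{r'}$ a.e. on $B(z,r')$. Lemma \ref{jensen} with $p=N$ gives
\begin{align*}
w(B(z,r'))\leq Ce^{Nv_r(x)}\sup_y\int_{B(z,r')}\max\Big\{1,\frac{r'}{d(\cdot,y)}\Big\}^{N/2}\leq Cr^Ne^{Nv_r(x)}.
\end{align*}
By doubling, $w(B(x,r))\leq Cw(B(z,r'))$. This proves \eqref{volume}.

Let $x'$ be the other endpoint of the geodesic. The balls $B(x,r/4)$ and $B(x',r/4)$ are disjoint subsets of $B(x,r)$, and $w(B(x',r/4))\geq D^{-3}w(B(x,r))$. So $w(B(x,r/4))\leq(1-D^{-3})w(B(x,r))$. Iterating, we find $\kappa\in(0,1]$ such that
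\begin{align*}
w(B(x,r))\leq C(r/R)^{N\kappa}\,w(B(x,R))\qquad\text{for }r\leq R\leq\diam X.
\end{align*}
In view of \eqref{volume}, this is \eqref{slope}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general thm}]
Take $v$ and $c$ from Lemma \ref{reduction}. On $\HH^n$, adding a constant to $u$ does not affect (2) or (3), and it is compensated in \eqref{jac} and \eqref{bilip} by composing $f$ with a dilation. So we may assume $c=0$. By \eqref{b3}, condition (3) is equivalent to \eqref{slope}, up to a controlled change of $A$.

Assume (1), and let $\eta_f$ be the distortion function of $f$. By (F2), $\int_Be^{Nu}\simeq|f(B)|$ for every ball $B$. If $B(x,r)\neq X$, let $\lambda$ be the distance from $f(x)$ to $X\setminus f(B(x,r))$. Then
\begin{align*}
B(f(x),\lambda)\subset f(B(x,r))\subset f(B(x,2r))\subset\bar B(f(x),\eta_f(2)\lambda),
\end{align*}
and (2) follows. Lemma \ref{doubling} shows that (2) implies (3). If (3) holds, Theorem \ref{potential thm} gives (1). Since $|u-v|\leq C$ outside $Z$, Lemma \ref{length} gives $d_u(x,y)\simeq\ell(x,d(x,y))$. So \eqref{bilip} follows from \eqref{two sided}.
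\end{proof}

\subsection{Logarithmic potentials}

The function $v=\Lambda_\mu$ is itself of the form \eqref{v def}, with $\nu=|\mu|$. Indeed, write $\mu=\sigma|\mu|$ with $\sigma=\pm1$. Take $\varphi(y,\tau)=\sigma(y)(\log^+d(o,y)-\tau)$ on $\HH^n$, and $\varphi(y,\tau)=\sigma(y)\max\{-\tau,0\}$ on closed $X$. By Fubini's theorem,
\begin{align}\label{flux}
v_r(x)-v_R(x)=\int_r^R\mu(B(x,t))\frac{\mathrm dt}t\qquad\text{for }0<r\leq R\leq\diam X.
\end{align}

\begin{lem}\label{threshold}
The potential $\Lambda_\mu$ satisfies \eqref{slope} for some $\kappa,A$ if and only if $\mu(\{x\})<1$ for every $x$ and, when $X=\HH^n$, also $\mu(\HH^n)<1$.
\end{lem}

\begin{proof}
For necessity, divide \eqref{flux} by $\log(R/r)$ and let $r\to0$. On $\HH^n$, also let $R\to\infty$ with $r$ fixed.

For sufficiency, note that only finitely many atoms have mass above $1/2$. So there is $\kappa\in(0,1/2]$ with $\mu(\{x\})\leq1-2\kappa$ for all $x$, and with $\mu(\HH^n)\leq1-2\kappa$ if $X=\HH^n$.

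There is $r_0>0$ such that $\mu(B)\leq1-\kappa$ for all balls of radius at most $r_0$. Otherwise we find balls $B_j$ with radii tending to $0$ and $\mu(B_j)>1-\kappa$. Along a subsequence, either they leave every compact set, and $|\mu|(B_j)\to0$, or they shrink to a point $x$, and $|\mu|(B_j\setminus\{x\})\to0$. Both are impossible. For closed $X$, \eqref{flux} now gives \eqref{slope} with $A=\|\mu\|\log^+(1/r_0)$.

On $\HH^n$, choose $R_0$ with $|\mu|(\HH^n\setminus B(o,R_0))\leq\kappa$. If $|t-d(o,x)|>R_0$, then $B(x,t)$ either contains $B(o,R_0)$ or is disjoint from it. In both cases $\mu(B(x,t))\leq1-\kappa$. The remaining radii $t\geq r_0$ have measure at most $2R_0/r_0$ with respect to $\mathrm dt/t$. So \eqref{slope} holds with $A=2\|\mu\|R_0/r_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main thm} and Corollary \ref{cor closed}]
The equivalences and \eqref{bilip} follow from Theorem \ref{general thm} with $G=\mathrm{id}$, together with \eqref{b3}, Lemma \ref{threshold} and (F1). Under the quantitative hypotheses, \eqref{flux} gives \eqref{slope} with $A=0$ in Theorem \ref{main thm}, and with $A=M\log^+(1/r_0)$ in Corollary \ref{cor closed}. This gives the stated dependence of the constants.
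\end{proof}

\begin{rem}\label{rem beta}
We also obtain the sharp bound on the positive mass for quasilogarithmic potentials. Suppose $\eta(t)\leq C_1t^\beta$ for $t\geq1$. By Lemma \ref{reduction}, the conditions of Theorem \ref{general thm} hold whenever
\begin{align*}
\mu^+(X)<1/\beta,
\end{align*}
however large the finite mass $\mu^-(X)$ is. To see that $1/\beta$ is optimal for each $\beta\geq1$, apply Theorem \ref{potential thm} on $\HH^n$ to $v=(\beta-1)\log d(o,\cdot)$. After a translation, it gives a map $G$ with $G(o)=o$ and
\begin{align*}
d(G(x),G(y))\simeq d(x,y)\max\{d(x,y),d(o,x)\}^{\beta-1}.
\end{align*}
This $G$ has a distortion function bounded by $Ct^\beta$ for $t\geq1$. For $\mu=\beta^{-1}\delta_o$, the weight $e^{N\Lambda_\mu\circ G}\simeq d(o,\cdot)^{-N}$ is not locally integrable.
\end{rem}

\subsection{\texorpdfstring{$Q'$}{Q'} curvature}

\begin{proof}[Proof of Corollary \ref{cor Q}]
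Put $\mathrm d\mu=Q'_{\hat\theta}\ud V_{\hat\theta}/c'$. This measure has a smooth density, so it has no atoms. Since $\|y^{-1}x\|\simeq d(x,y)$, formula \eqref{normal} gives $|u-\Lambda_\mu-c|\leq C\|\mu\|$ for some $c\in\R$ and an absolute constant $C$. A dilation absorbs $c$. So sufficiency and the quantitative statement follow from Theorem \ref{main thm}.

Conversely, let $f$ be an $L$-bi-Lipschitz map of $(\HH^1,d_u)$ onto $(\HH^1,d)$. Since $u$ is continuous, $d_u$ induces the usual topology, and $d_u(x,y)/d(x,y)\to e^{u(x)}$ as $y\to x$. Hence $f$ is quasiconformal. For small $r$, the set $f(B(x,r))$ lies between the balls about $f(x)$ of radii $(2L)^{\pm1}re^{u(x)}$. So $J_f\simeq e^{4u}\simeq e^{4\Lambda_\mu}$, and Theorem \ref{main thm} gives $\mu(\HH^1)<1$.
\end{proof}

\section{Appendix}\label{appendix}

\begin{proof}[Proof of Lemma \ref{basic}]
The function $\log\max\{r,d(x,y)\}$ is $1$-Lipschitz in $\log r$. By the triangle inequality, it changes by at most $\log(1+d(x,x')/r)$ when $x$ is replaced by $x'$. Since $\varphi$ is $1$-Lipschitz and the integral $v_1(o)$ converges absolutely, so does every $v_r(x)$, and \eqref{b1} holds. The identity
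\begin{align*}
\log\max\{r,d(x,y)\}-\log d(x,y)=\log^+\frac r{d(x,y)}
\end{align*}
gives \eqref{b2}. Finally, for $r\leq\diam X$,
\begin{align*}
\int_Xb_r=\int_X\int_0^r|B(y,t)|\frac{\mathrm dt}t\ud\nu(y)\leq C(X)Mr^N.
\end{align*}
Thus $|Z|=0$, and \eqref{b3} follows from \eqref{b1} and \eqref{b2}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{reduction}]
Define $\mu'(E)=\mu(G(E))$, and write $\mu'=\sigma|\mu'|$ with $\sigma=\pm1$. Then
\begin{align}\label{pullback}
u(x)=\int_X\big(\log^+d(o,G(y))-\log d(G(x),G(y))\big)\ud\mu'(y).
\end{align}
Put
\begin{align*}
L(y,\tau)=\log\max\big\{d(G(x),G(y)):d(x,y)\leq e^\tau\big\}.
\end{align*}
This is Borel and locally bounded in $y$. For $\tau\leq\tau'$ we have
\begin{align}\label{L growth}
0\leq L(y,\tau')-L(y,\tau)\leq\log\eta(e^{\tau'-\tau}).
\end{align}
Indeed, if some point has distance exactly $e^\tau$ from $y$, this follows from quasisymmetry. Otherwise $B(y,e^\tau)=X$ by connectedness, and the difference is zero. In the same way,
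\begin{align}\label{L compare}
0\leq L(y,\log d(x,y))-\log d(G(x),G(y))\leq\log\eta(1).
\end{align}

Let $\tilde L(y,\cdot)$ be the piecewise linear function which agrees with $L(y,\cdot)$ on the integers, and let $k=1+\log\eta(e)$. By \eqref{L growth}, $\tilde L$ is nondecreasing and $k$-Lipschitz in $\tau$, and $|\tilde L-L|\leq k$. For closed $X$ it is constant on $\tau\geq0$. Hence
\begin{align*}
\nu=k|\mu'|,\qquad\varphi(y,\tau)=\frac{\sigma(y)}k\Big(\tilde L\big(y,\log^+d(o,y)\big)-\tilde L(y,\tau)\Big)
\end{align*}
define a potential $v$ of mass $k\|\mu\|$. By \eqref{pullback} and \eqref{L compare}, $|u-v-c|\leq2k\|\mu\|$ outside $Z$, where
\begin{align*}
c=\int_X\Big(\log^+d(o,G(y))-\tilde L\big(y,\log^+d(o,y)\big)\Big)\ud\mu'(y).
\end{align*}
The last integrand is bounded. This is clear for $d(o,y)\leq1$. For $d(o,y)\geq1$ it follows from \eqref{L compare} with $x=o$, because there $d(G(o),G(y))$ is comparable to $\max\{1,d(o,G(y))\}$. If $X$ is closed, then $-\log2\leq L(y,0)\leq0$, so $|c|\leq\|\mu\|\log2$ and we may replace $c$ by $0$.

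Finally, for $r\leq R$,
\begin{align*}
v_r(x)-v_R(x)=\int_X\Big(\tilde L\big(y,\log\max\{R,d(x,y)\}\big)-\tilde L\big(y,\log\max\{r,d(x,y)\}\big)\Big)\ud\mu'(y).
\end{align*}
If $\eta(t)\leq C_1t^\beta$ for $t\geq1$, then by \eqref{L growth} the integrand lies between $0$ and $\beta\log(R/r)+\log C_1+2k$. This proves the last assertion.
\end{proof}

\end{document}
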